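\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{decomp}{Decomposition Lemma}
\newtheorem*{positiv}{Positivity Lemma}
\newtheorem*{ranklem}{Dimension Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calU}{\mathcal{U}}
\DeclareMathOperator{\mis}{mis}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Var}{Var}

\title{Extension Complexity of Graph Isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

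\begin{abstract}
\noindent
We show that no polynomial-size linear relaxation of the set of permutations decides graph isomorphism. Any relaxation whose optimum is positive, by however little, on all non-isomorphic pairs of $n$-node graphs has size exponential in $n^{1/5-o(1)}$. Earlier lower bounds for this problem applied only to particular hierarchies or to symmetric programs. If the optimum must be at least $1$, the optimal size for bounded-degree graphs is $2^{\Theta(n)}$. We also give a relaxation of size $2^{O(n)}$ that decides all pairs, whereas the Sherali--Adams and Lasserre hierarchies need size $n^{\Omega(n)}$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ and $H$ be graphs on the node set $[n]$. A \emph{mismatch} of a permutation $\pi\in S_n$ is a pair $\{u,u'\}$ that is an edge of $G$ while $\{\pi(u),\pi(u')\}$ is not an edge of $H$, or vice versa. Write $\mis(G,H;\pi)$ for the number of mismatches. A natural test for isomorphism is to minimize this quantity over a relaxation of $S_n$ and to check whether the optimum is zero.

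Formally, an \emph{isomorphism LP} consists of a polyhedron $Q$, a point $q_\pi\in Q$ for each $\pi\in S_n$, and an affine function $f_{G,H}$ for each pair of graphs, such that
\[
f_{G,H}(q_\pi)~=~\mis(G,H;\pi)\qquad\text{for all }G,H,\pi.
\]
Its \emph{size} is the number of inequalities defining $Q$; equations and variables are free. It \emph{decides} a non-isomorphic pair if $\inf_Q f_{G,H}>0$, and we call this optimum the \emph{gap}. We assume nothing about symmetry, uniformity, or the coefficients. As in the framework of Yannakakis~\cite{Yan91}, the input enters only through the objective. Some such restriction is needed, since a program that is computed from the input could simply run Babai's algorithm~\cite{Bab16}.

\paragraph{Beyond hierarchies.}
The oldest LP test, due to Tinhofer~\cite{Tin86} (see also~\cite{RSU94}), asks for a doubly stochastic matrix that intertwines the two adjacency matrices. Stronger relaxations, with a variable for each pair of assignments $u\mapsto v$, $u'\mapsto v'$, were studied by Onn~\cite{Onn09} and by Aurora and Mehta~\cite{AM14}. A test that asks whether all mismatching variables can vanish fits our definition, because nonnegative variables vanish exactly when their sum does. This covers the Sherali--Adams hierarchy, whose second level already implies Tinhofer's constraints.

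Can some polynomial-size relaxation decide all pairs? The graphs of Cai, F\"urer, and Immerman~\cite{CFI92} defeat $\Omega(n)$ levels of Sherali--Adams~\cite{AM13,Mal14} and of Lasserre~\cite{OWWZ14,SSC14}. Atserias, Dawar, and Ochremiak~\cite{ADO21} proved lower bounds for symmetric programs in a related model. These results do not exclude a well-chosen asymmetric polyhedron, and asymmetry can save a superpolynomial factor~\cite{KPT12}. Lower bounds for exact extended formulations~\cite{FMPTW15} do not exclude one either, since a test only has to tell zero from positive. To our knowledge, no superpolynomial lower bound was known for general isomorphism LPs.

\subsection{Our results}

Our main result answers the question in the negative.

\begin{theorem}\label{thm:main}
Every isomorphism LP that decides all non-isomorphic pairs of $n$-node graphs has size $2^{\Omega((n/\log^2 n)^{1/5})}$.
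\end{theorem}

The theorem allows the gap to be arbitrarily small. This matters, because even a polynomial-size LP with $0/\pm1$ coefficients can have optimum $2^{-n^{10}}$. When the gap is not that small we get a sharp bound.

\begin{theorem}\label{thm:gap}
There are constants $\Delta$ and $c>0$ such that, for large $n$, every isomorphism LP with gap at least $\gamma>0$ on all non-isomorphic pairs of maximum degree at most $\Delta$ has size at least $\gamma2^{cn}-1$. Conversely, for every fixed $\Delta$, gap $1$ can be achieved on these pairs with size $2^{O(n)}$.
\end{theorem}

A linear number of levels of a hierarchy has size $n^{\Omega(n)}$. Our last result shows that this is not optimal.

\begin{theorem}\label{thm:upper}
There is an isomorphism LP of size $2^{O(n)}$ that decides all non-isomorphic pairs of $n$-node graphs.
\end{theorem}

Theorems~\ref{thm:main} and~\ref{thm:upper} do not match, and we have not determined the exact exponent for arbitrarily small gaps. We also do not treat semidefinite relaxations.

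\subsection{Our approach}

We encode a lifted Tseitin contradiction as an isomorphism problem, so that mismatches count violated parity constraints (Section~\ref{sec:reduction}). Lifted Tseitin problems and witness-preserving reductions were used for extension complexity by G\"o\"os, Jain, and Watson~\cite{GJW18}, who treat the number of violations minus one. Here we must treat the number of violations minus an arbitrary positive amount.

The usual arguments~\cite{CLRS16,KMR17} approximate the terms of a nonnegative factorization and so incur an additive error, which hides a small gap. We avoid this error in two steps. First, a separation argument reweights the columns so that every term becomes \emph{exactly} a mixture of dense distributions in the sense of~\cite{GLMWZ16}. This lets us subtract the parts that certify a violation, however large they are. Second, we rule out the remainder by a dimension count, which is insensitive to scale. That count adapts the rank method of Razborov~\cite{Raz90}, in the form developed by Pitassi and Robere~\cite{PR18}.

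For other problems, exponential lower bounds of the kind in Theorem~\ref{thm:gap} appear in~\cite{Rot17,BP15,BI26}. The need to handle every positive gap also arises for monotone linear programs and separation complexity~\cite{OP17,Hru20}. Part~\cite{Par26} gives an account of that difficulty, and exponential bounds for the related Lov\'asz--Schrijver proof system were announced in~\cite{LS26}. Our proofs do not use these results.

Theorem~\ref{thm:upper} combines hashing with the decomposition into sections from the exponential-time isomorphism algorithms of Goldberg and Corneil~\cite{Gol83,CG84}.

\subsection{Background}

Logarithms are base $2$, and $[\,\cdot\,]$ denotes an indicator.

\emph{Factorizations.} By LP duality, an affine function with minimum $\gamma$ on $Q$ equals $\gamma$ plus a nonnegative combination of the slacks of the inequalities of $Q$. Evaluating at the points $q_\pi$ gives the following.

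\begin{fact}\label{fact:dual}
Given an isomorphism LP of size $s$, there are nonnegative functions $a_t,b_t$ such that, for every pair $(G,H)$ that it decides with gap $\gamma(G,H)$,
\[
\mis(G,H;\pi)~=~\gamma(G,H)+\sum_{t=1}^s a_t(\pi)\,b_t(G,H)\qquad\text{for all }\pi.
\]
\end{fact}

\emph{Building programs.} Let $\calF$ be a family of nonnegative functions on $S_n$ whose span contains all functions $[\pi(u)=v][\pi(u')=v']$. Let $Q(\calF)$ be the set of linear functionals $L$ on that span with $L(1)=1$ and $L(f)\ge0$ for all $f\in\calF$. Take $q_\pi$ to be evaluation at $\pi$, and put $f_{G,H}(L)=L(\mis(G,H;\cdot))$. This is an isomorphism LP of size $|\calF|$.

\emph{Hypercontractivity.} A polynomial $f$ of degree $j$ in independent uniform signs satisfies $\|f\|_q\le(q-1)^{j/2}\|f\|_2$ for every $q\ge2$~\cite[Chapter~9]{ODo14}.

\section{Tseitin Problem}

\subsection{Query version}

Fix a simple $3$-regular expander $\Gamma=(V,E)$ with $E=[N]$. That is, for an absolute constant $C_0\ge1$, every $R\subseteq V$ with $|R|\le|V|/2$ satisfies $|R|\le C_0|\partial R|$, where $\partial R$ is the set of edges leaving $R$. Such graphs exist for all large even $|V|$. Fix signs $c_v$ with $\prod_v c_v=-1$. For $z\in\{\pm1\}^N$ put
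\[
\chi_v(z)=c_v\prod_{e\ni v}z_e,\qquad \chi_R=\prod_{v\in R}\chi_v,\qquad \viol(z)=\sum_{v\in V}\frac{1-\chi_v(z)}2 .
\]
Thus $\chi_R=\pm z^{\partial R}$, where $z^S=\prod_{e\in S}z_e$. Since $\chi_V=-1$, we always have $\viol(z)\ge1$.

We use the standard pseudo-density for parity constraints~\cite{Gri01,Sch08}. Set
\[
d=\lfloor|V|/4\rfloor,\qquad \kappa=\frac{d}{2C_0},\qquad k=\lfloor\kappa/4\rfloor,\qquad D=\sum_{|R|\le d}\chi_R .
\]
Both $\kappa$ and $k$ are $\Theta(N)$, and $|D|\le2^N$ pointwise.

For $I\subseteq[N]$ with $|I|\le k$, let $\calR_I$ be the family of all $R$ with $|R|\le|V|/2$ and $\partial R\subseteq I$. By expansion its members have size at most $C_0k\le d/2$. An assignment $\beta\in\{\pm1\}^I$ is \emph{consistent} if $\chi_R(\beta)=1$ for all $R\in\calR_I$.

\begin{lemma}\label{lem:D}
Let $N$ be large, let $|I|\le k$, and let $\beta\in\{\pm1\}^I$.
\begin{enumerate}
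\item[(a)] If $|R_0|\le d/2$, then $(1-\chi_{R_0})D$ is a linear combination of monomials $z^S$ with $|S|>\kappa$.
\item[(b)] If $\beta$ is consistent, then setting $z_I=\beta$ turns $D$ into $|\calR_I|\cdot\bigl(1+\sum_{\emptyset\ne S\subseteq[N]\smallsetminus I}\theta_Sz^S\bigr)$ with all $|\theta_S|\le1$.
\item[(c)] For uniform $z$ we have $\E[D]=1$ and $\E[D\cdot\viol]=0$. Also, $\E[D\cdot[z_I=\beta]]$ is positive if $\beta$ is consistent and zero otherwise. In particular, some $\beta\in\{\pm1\}^I$ is consistent.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The term $\chi_R$ survives in $D-\chi_{R_0}D$ only if exactly one of $R$ and $R\triangle R_0$ has size at most $d$. Then $d/2<|R|\le3d/2\le|V|/2$, so $|\partial R|>\kappa$.

(b) If $R$ and $R'$ contribute to the same monomial after the substitution, then $\partial(R\triangle R')\subseteq I$ and $|R\triangle R'|\le2d\le|V|/2$. So $R\triangle R'\in\calR_I$, and each monomial receives at most $|\calR_I|$ contributions of $\pm1$. The constant term receives a $+1$ from exactly the members of $\calR_I$.

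(c) The first identity is (b) for $I=\emptyset$, and the second is (a) for singletons. The consistent case follows from (b). If $\chi_{R_0}(\beta)=-1$ for some $R_0\in\calR_I$, then $[z_I=\beta]=[z_I=\beta](1-\chi_{R_0})/2$. This function has degree at most $k<\kappa$, so (a) makes the expectation zero. Finally, the expectations sum to $1$ over all $\beta$.
\end{proof}

\subsection{Lifted version}

For a parameter $m$, a \emph{table} is a matrix $x\in\{\pm1\}^{N\times m}$ and a \emph{selector} is a vector $y\in[m]^N$. Together they define
\[
z(x,y)~=~(x_{1,y_1},\ldots,x_{N,y_N}).
\]
We write $z$ for $z(x,y)$ when the arguments are clear.

\section{Reduction}\label{sec:reduction}

We use the parity gadgets of~\cite{CFI92}, arranged so that the permutation depends only on the table and the graphs depend only on the selector.

\begin{lemma}\label{lem:reduction}
For every $n\ge C_1Nm^2$, where $C_1$ is an absolute constant, there are $n$-node graphs $G_y\not\cong H_y$ of maximum degree $O(m)$ and permutations $\pi_x$ such that
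\[
\mis(G_y,H_y;\pi_x)~=~4\viol(z(x,y))\qquad\text{for all }x,y.
\]
\end{lemma}

\begin{proof}
\emph{The common graph.} The \emph{basic variables} are the pairs $(e,j)\in[N]\times[m]$. For any two basic variables $\xi_1,\xi_2$ whose edges are distinct and share a node of $\Gamma$, there is also a \emph{product variable} $\xi=\xi_1\xi_2$. Each variable $\xi$ gets a class of two nodes $\xi^+,\xi^-$. Each product variable gets a further class of four nodes $(s_1,s_2)\in\{\pm1\}^2$, where $(s_1,s_2)$ is adjacent to $\xi_1^{s_1}$, $\xi_2^{s_2}$, and $\xi^{s_1s_2}$.

To make the classes recognizable, add a path with one node for each class, and join that node to all members of its class. Attach a leaf to every path node and a second leaf to the first one. Pad with isolated nodes.

\emph{The two graphs.} For each $v\in V$ fix an order $e_1,e_2,e_3$ of its edges, and put $\xi=(e_1,y_{e_1})(e_2,y_{e_2})$ and $\eta=(e_3,y_{e_3})$. For both signs $s$, add the edge $\xi^s\eta^s$ to $G_y$ and the edge $\xi^s\eta^{c_vs}$ to $H_y$.

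\emph{The permutation.} Put $\val(e,j)=x_{e,j}$ and $\val(\xi_1\xi_2)=\val(\xi_1)\val(\xi_2)$. Let $\pi_x$ send $\xi^s$ to $\xi^{s\val(\xi)}$ and $(s_1,s_2)$ to $(s_1\val(\xi_1),s_2\val(\xi_2))$, fixing all other nodes. This is an automorphism of the common graph. The two edges added for $v$ are mapped correctly if $\chi_v(z)=1$. Otherwise all four pairs between the two classes are mismatches. This proves the identity.

\emph{Non-isomorphism.} The only nodes of degree one are the attached leaves. So an isomorphism fixes the path pointwise and preserves every class. It therefore acts on each variable by a sign, and the four-node classes force the sign of $\xi_1\xi_2$ to be the product of the signs of $\xi_1$ and $\xi_2$. The signs of the basic variables then form a table $x$ with $\viol(z(x,y))=0$, which is impossible.
\end{proof}

By Fact~\ref{fact:dual}, an isomorphism LP of size $s$ that decides all the pairs $(G_y,H_y)$ yields nonnegative functions with
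\begin{equation}\label{eq:fact}
4\viol(z(x,y))~=~\sum_{t=0}^s a_t(x)\,b_t(y),\qquad a_0\equiv1,\qquad b_0(y)>0\ \text{ for all }y.
\end{equation}
Here $b_0(y)$ is the gap on $(G_y,H_y)$.

\section{Lower Bound for Arbitrary Gaps}

In this section we prove Theorem~\ref{thm:main}. Put $q=\lceil N\log N\rceil$ and $m=50qN$. We show that \eqref{eq:fact} forces $s\ge2^k$ for large $N$. Since $Nm^2=O(N^5\log^2N)$, the theorem follows by taking $N$ as large as Lemma~\ref{lem:reduction} permits.

\subsection{High-level intuition}

We would like to multiply \eqref{eq:fact} by $D$ and average. The left side should give zero, the term $t=0$ should be positive, and no other term should be negative. The obstacle is that some terms are concentrated on violated constraints. They contribute approximately zero, but they may be so much larger than $b_0$ that the approximation error dominates. We therefore move these parts to the left side and rescale what remains to have mass one. The remainder correlates positively with $D$, yet it is still a combination of a few functions multiplied by constraints. These two properties turn out to be incompatible.

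\subsection{Preliminaries}

A \emph{pattern} is a pair $\rho=(I,\alpha)$ with $I\subseteq[N]$, $|I|\le k$, and $\alpha\in[m]^I$. There are at most $2^Nm^k$ patterns. A distribution $\nu$ on $[m]^N$ is \emph{$\rho$-dense} if it is supported on $\{y:y_I=\alpha\}$ and
\[
\Pr_{y\sim\nu}[y_S=\sigma]~\le~(2/m)^{|S|}\qquad\text{for all }S\subseteq[N]\smallsetminus I\text{ and }\sigma\in[m]^S.
\]
The $\rho$-dense distributions form a nonempty polytope. Each of them satisfies $\nu(y)\le2^Nm^{k-N}$ for all $y$.

A pattern $\rho$ is \emph{consistent with $x$} if the assignment $(x_{e,\alpha_e})_{e\in I}$ is consistent. By Lemma~\ref{lem:D}(c), a uniformly random table has this property with probability at least $2^{-k}$. All random tables in this section are uniform.

\subsection{Proof outline}

The proof uses three lemmas. The first gives a decomposition with no error term, at the price of reweighting the selectors.

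\begin{decomp}
Let $b_0,\ldots,b_s\colon[m]^N\to\R_{\ge0}$ with $s<2^k$. There are a probability distribution $w$ on $[m]^N$, numbers $\lambda_{t,\rho}\ge0$, and $\rho$-dense distributions $\nu_{t,\rho}$ such that
\[
w\cdot b_t~=~\sum_\rho\lambda_{t,\rho}\,\nu_{t,\rho}\qquad\text{for every }t.
\]
\end{decomp}

The second says that a dense distribution almost always correlates with $D$, unless its pattern is inconsistent.

\begin{positiv}
Let $\nu$ be $\rho$-dense. With probability at least $1-2^{-q}$ over $x$, either $\rho$ is inconsistent with $x$ or $\E_{y\sim\nu}[D(z(x,y))]\ge1/2$.
\end{positiv}

The third limits such correlations for combinations of constraints. Its statement places no bound on the coefficients of the combination.

\begin{ranklem}
Let $\calH$ be a set of functions on $[m]^N$, and let $X$ be a set of tables of probability $\delta$. Suppose that for each $x\in X$ there is a distribution $P_x$ on $[m]^N$ such that
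\begin{enumerate}
\item[(i)] $P_x$ is a linear combination of functions $y\mapsto h(y)\bigl(1-\chi_R(z(x,y))\bigr)$ with $h\in\calH$ and $|R|\le d/2$;
\item[(ii)] $P_x(y)\le2^Nm^{k-N}$ for all $y$;
\item[(iii)] $\E_{y\sim P_x}[D(z(x,y))]\ge1/2$.
\end{enumerate}
Then $|\calH|\ge\delta\,2^{-4N-2}\,m^{\kappa-k}$.
\end{ranklem}

\subsection{Deriving the contradiction}

Suppose that \eqref{eq:fact} holds with $s<2^k$, and apply the Decomposition Lemma. Since $b_0$ is positive everywhere, $\lambda_{0,\rho_0}>0$ for some pattern $\rho_0$.

Let $X$ be the set of tables that are consistent with $\rho_0$ and for which the conclusion of the Positivity Lemma holds for every $\nu_{t,\rho}$. There are at most $2^{k+N}m^k$ pairs $(t,\rho)$. For large $N$ we have $m\le N^3$ and $k\le N/48$, so $2^{k+N}m^k\cdot2^{-q}\le2^{-k-1}$. Hence $X$ has probability at least $2^{-k-1}$.

For $x\in X$ define
\[
P_x~=~\frac1{Z_x}\sum_t\ \sum_{\rho\text{ consistent with }x}a_t(x)\,\lambda_{t,\rho}\,\nu_{t,\rho},
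\]
where $Z_x$ normalizes the total mass to one. Note that $Z_x\ge\lambda_{0,\rho_0}>0$. As a mixture of dense distributions with consistent patterns, $P_x$ satisfies (ii) and (iii).

For (i), multiply \eqref{eq:fact} by $w$ and rearrange:
\[
Z_xP_x~=~2\sum_{v\in V}w\cdot(1-\chi_v(z))~-~\sum_t\ \sum_{\rho\text{ inconsistent with }x}a_t(x)\,\lambda_{t,\rho}\,\nu_{t,\rho}.
\]
If $\rho=(I,\alpha)$ is inconsistent with $x$, then some $R\in\calR_I$ has $\chi_R(z(x,y))=-1$ throughout the support of $\nu_{t,\rho}$. Thus $\nu_{t,\rho}=\nu_{t,\rho}\cdot(1-\chi_R(z))/2$. So (i) holds with $\calH$ consisting of $w$ and all the $\nu_{t,\rho}$, and $|\calH|\le2^{2N+1}m^k$.

The Dimension Lemma now gives $m^{\kappa-2k}\le2^{7N+4}$. But $\kappa-2k\ge\kappa/2=\Omega(N)$ and $m\ge N$, which is a contradiction for large $N$. It remains to prove the three lemmas.

\subsection{Proof of the Decomposition Lemma}

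We start with a standard observation~\cite{GLMWZ16}.

\begin{claim}\label{clm:dense}
Every $Y\subseteq[m]^N$ with $|Y|\ge2^{-k}m^N$ supports a $\rho$-dense distribution for some pattern $\rho$.
\end{claim}

\begin{proof}
Choose $I$ of maximum size such that $\Pr_{y\in Y}[y_I=\alpha]\ge(2/m)^{|I|}$ for some $\alpha$; the empty set qualifies. Then $2^{-k}m^N(2/m)^{|I|}\le m^{N-|I|}$, so $|I|\le k$. By maximality, the uniform distribution on $\{y\in Y:y_I=\alpha\}$ is $(I,\alpha)$-dense.
\end{proof}

Let $\calC$ be the cone generated by the $\rho$-dense distributions, over all patterns $\rho$. It is polyhedral, and hence closed. Each of its elements can be written with one dense distribution per pattern, by convexity. So it suffices to show that $\calC^{s+1}$ meets the compact convex set of tuples $(wb_0,\ldots,wb_s)$, where $w$ ranges over all distributions.

Suppose it does not. Strict separation gives functions $\phi_0,\ldots,\phi_s$ such that $\langle\phi_t,\nu\rangle\ge0$ for all $\nu\in\calC$, while $\sum_t\langle\phi_t,wb_t\rangle<0$ for every $w$. Taking point masses for $w$, we get
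\[
\sum_t\phi_t(y)\,b_t(y)~<~0\qquad\text{for every }y.
\]
Since the $b_t$ are nonnegative, at every $y$ some $\phi_t$ is negative. Hence one $\phi_t$ is negative on at least a $1/(s+1)\ge2^{-k}$ fraction of $[m]^N$. By Claim~\ref{clm:dense} that set supports some distribution $\nu\in\calC$. Then $\langle\phi_t,\nu\rangle<0$, a contradiction.\qed

\subsection{Proof of the Positivity Lemma}

Let $\rho=(I,\alpha)$. Fix the rows of $x$ indexed by $I$, and assume that they make $\rho$ consistent. By Lemma~\ref{lem:D}(b),
\[
\E_{y\sim\nu}[D(z)]~=~|\calR_I|\Bigl(1+\sum_{j\ge1}f_j\Bigr),\qquad
f_j~=~\sum_{\substack{S\subseteq[N]\smallsetminus I\\|S|=j}}\theta_S\sum_{\sigma\in[m]^S}\Pr_\nu[y_S=\sigma]\prod_{e\in S}x_{e,\sigma_e}.
\]
The $\theta_S$ do not depend on the remaining rows, and distinct pairs $(S,\sigma)$ give distinct monomials in those rows. By density,
\[
\|f_j\|_2^2~\le~\sum_S\sum_\sigma\Pr_\nu[y_S=\sigma]^2~\le~(2N/m)^j .
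\]
Hypercontractivity gives $\|f_j\|_q\le(2qN/m)^{j/2}=5^{-j}$, so $\|\sum_jf_j\|_q\le1/4$. By Markov's inequality, $|\sum_jf_j|>1/2$ has probability at most $2^{-q}$. Since $|\calR_I|\ge1$, the lemma follows.\qed

\subsection{Proof of the Dimension Lemma}

We work in $\R^{[m]^N}$ with the standard inner product. For a table $x$, put $D_x(y)=D(z(x,y))$ and $\Pi_x(y)=\prod_{e\in[N]}x_{e,y_e}$.

Let $\calU$ be the span of all products $hg$, where $h\in\calH$ and $g$ depends on at most $N-\kappa$ coordinates of $y$. This space does not depend on $x$, and
\[
\dim\calU~\le~|\calH|\cdot2^Nm^{N-\kappa}.
\]
Let $x\in X$. By (i) and Lemma~\ref{lem:D}(a), the function $P_xD_x$ is a combination of functions $h\cdot z^S$ with $|S|>\kappa$. Multiplying by $\Pi_x$ replaces $z^S$ with $z^{[N]\smallsetminus S}$. Therefore $P_xD_x\Pi_x\in\calU$.

Write $\widetilde\Pi_x$ for the orthogonal projection of $\Pi_x$ onto $\calU$. By (iii), Cauchy--Schwarz, and (ii),
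\[
\tfrac14~\le~\langle P_xD_x\Pi_x,\Pi_x\rangle^2~\le~\|P_xD_x\|^2\,\|\widetilde\Pi_x\|^2~\le~8^Nm^{k-N}\,\|\widetilde\Pi_x\|^2 .
\]
On the other hand, $\E_x[\Pi_x(y)\Pi_x(y')]=[y=y']$ for a uniform table, and so $\E_x\|\widetilde\Pi_x\|^2=\dim\calU$. Hence $\dim\calU\ge\delta\,2^{-3N-2}m^{N-k}$. Comparing the two bounds on $\dim\calU$ proves the lemma.\qed

\section{Tight Bounds for Large Gaps}

In this section we prove Theorem~\ref{thm:gap}.

\subsection{Lower bound}

Now $m$ is an even constant, so Lemma~\ref{lem:reduction} gives bounded-degree graphs and allows $N=\Theta(n)$. Put $K=(m-1)/4$, and choose $m$ so that $K^{k/2}\ge16^N$. The rows of $x$ are independent, uniformly random \emph{balanced} sign vectors. For such a table, $z(x,y)$ is uniform when $y$ is uniform.

For $\omega\in\{+,-,*\}^N$, let $1_\omega$ be the indicator of the corresponding subcube, and let $|\omega|$ be the number of coordinates that it fixes.

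\begin{lemma}\label{lem:junta}
For every $b\colon[m]^N\to[0,1]$ there are numbers $b_\omega=b_\omega(x)\ge0$ such that
\[
\E_y[\,b(y)\mid z(x,y)=z\,]~=~\sum_\omega b_\omega1_\omega(z)\qquad\text{and}\qquad\E_x\sum_\omega K^{|\omega|}b_\omega^2~\le~1.
\]
\end{lemma}

\begin{proof}
Consider a single row $x\in\{\pm1\}^m$ and a function $g\colon[m]\to\R_{\ge0}$ with mean $\bar g$. Put $\epsilon=\E_j[x_jg(j)]$. The mean of $g$ over $\{j:x_j=z\}$ is $\bar g+z\epsilon$. We write it as $g_*+g_+[z=1]+g_-[z=-1]$, where
\[
g_*=\bar g-|\epsilon|,\qquad g_\pm=2\max(\pm\epsilon,0).
\]
These three numbers are nonnegative. Since $\E_x[\epsilon^2]=\Var(g)/(m-1)$,
\[
\E_x\bigl[g_*^2+Kg_+^2+Kg_-^2\bigr]~\le~\bar g^2+4K\,\E_x[\epsilon^2]~=~\E_j[g(j)^2].
\]
Apply this to the coordinates one after another. At each step, apply it to every function obtained so far and to every value of the unprocessed coordinates. Those functions are independent of the current row, so the expected weighted sum of mean squares never increases. It starts at $\E[b^2]\le1$.
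\end{proof}

Suppose that the gap is at least $\gamma$. Subtract $\gamma$ from $b_0$ in \eqref{eq:fact}, drop the terms with $b_t\equiv0$, and rescale so that each $b_t$ has maximum $1$. Then $4\viol=\gamma+\sum_ta_tb_t$ with at most $s+1$ terms, and $a_t\le4N$.

Apply Lemma~\ref{lem:junta} to each $b_t$, and put $T_t=(\sum_\omega K^{|\omega|}b_{t,\omega}^2)^{1/2}$. Fix a table with $\sum_tT_t\le s+1$. By Lemma~\ref{lem:D}(c), subcubes with $|\omega|\le k$ satisfy $\E[D1_\omega]\ge0$. So Cauchy--Schwarz gives
\[
\E_y[b_tD]~\ge~-2^N\sum_{|\omega|>k}b_{t,\omega}~\ge~-2^N3^{N/2}K^{-k/2}\,T_t~\ge~-4^{-N}T_t .
\]
Multiplying the factorization by $D$ and averaging over $y$ yields $0\ge\gamma-4N(s+1)4^{-N}$. Thus $s+1\ge\gamma2^N$ for large $N$.

\subsection{Upper bound}

Let Alice hold $\pi$, and let Bob hold non-isomorphic graphs $G,H$ of maximum degree at most $\Delta$.

\begin{claim}
They can deterministically find a mismatch with $O(n)$ bits of communication.
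\end{claim}

\begin{proof}
Some isomorphism type of connected component covers more nodes in $G$ than in $H$. Let $A$ and $B$ be these node sets. Bob sends $A$ and Alice returns $\pi(A)$. Bob picks $v\in\pi(A)\smallsetminus B$ and Alice returns $u=\pi^{-1}(v)$. The components $J\ni u$ and $J'\ni v$ are non-isomorphic.

Next Bob sends a coloring of $H$ with $\Delta^2+1$ colors in which the neighbors of each node have distinct colors. Alice returns the color of $\pi(w)$ for every $w$. Bob fixes a spanning tree of $J$ rooted at $u$ and predicts $\pi$ along it. He sets $\sigma(u)=v$, and for a child $w$ of $p$ he lets $\sigma(w)$ be the neighbor of $\sigma(p)$ that has the reported color, if there is one.

Suppose that Bob learns of a node of $J$ whose prediction is wrong or undefined. Binary search along its tree path, using $O(\log^2n)$ bits, finds a tree edge $pw$ with $p$ predicted correctly and $w$ not. This edge is a mismatch.

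It remains to find such a node or a mismatch, and we may assume that $\sigma$ is defined on all of $J$. If $\sigma$ maps two nodes to the same node, or changes their adjacency, Bob asks for their true images. Otherwise $\sigma(J)$ is a proper subset of $J'$, so some $\sigma(p)$ has a neighbor $v'\notin\sigma(J)$. Bob asks for $\pi(p)$ and $w=\pi^{-1}(v')$. If $\pi(p)\ne\sigma(p)$ or $w\in J$, he has found a wrong prediction. If not, $\{p,w\}$ is a mismatch.
\end{proof}

We turn the protocol into a formulation as Hrube\v{s}~\cite{Hru12} does. For a transcript $\tau$, let $\alpha_\tau(\pi)$ indicate that $\pi$ is compatible with it. Let $\calF$ consist of the $2^{O(n)}$ functions $\alpha_\tau\cdot[\pi(u)=v][\pi(u')=v']$. The transcripts compatible with Bob's input partition $S_n$, and each determines a mismatch $e_\tau$. Summing over these transcripts,
\[
\mis(G,H;\pi)-1~=~\sum_\tau\alpha_\tau(\pi)\sum_{e\ne e_\tau}[e\text{ is a mismatch}].
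\]
This is a nonnegative combination of members of $\calF$, so $Q(\calF)$ has gap at least $1$.

\section{Upper Bound for All Graphs}

In this section we prove Theorem~\ref{thm:upper}. Fixing the image of one node costs a hierarchy a factor of $n$ in size. We instead reveal only enough hash bits to identify the image within its color class. We then show that $O(n)$ such bits suffice in total.

\subsection{The program}

A \emph{seed} $r$ assigns an infinite bit string $r_u(v)$ to each $u,v\in[n]$. A \emph{view} over $r$ is the indicator of an event
\[
\text{``$\sigma_u$ is a prefix of $r_u(\pi(u))$ for every $u$, and $\pi(u_i)=v_i$ for $i=1,\ldots,p$'',}
\]
where the strings $\sigma_u$ have total length at most $Cn$ and $p\le\log n+1$. The constant $C$ and a list of $n^2+1$ seeds are chosen in Claim~\ref{clm:seed}. Let $\calF$ consist of all functions $W\cdot[\pi(u)=v][\pi(u')=v']$, where $W$ is a view over a listed seed. Then $|\calF|=2^{O(n)}$.

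The objective is nonnegative on $Q(\calF)$. Suppose for contradiction that $G\not\cong H$ and that some $L\in Q(\calF)$ has $L(\mis)=0$. Call a view $W$ \emph{live} if $L(W)>0$, and associate with it the doubly stochastic matrix
\[
X_{uv}~=~L(W\cdot[\pi(u)=v])/L(W).
\]

Lengthening a string, or revealing the image of one more node, splits a view into a sum of views. Hence a live view has a live extension of any permitted shape, and passing to it can only shrink the support of $X$. For the same reason, $L(W\cdot[\pi(u)=v][\pi(u')=v'])=0$ whenever the two assignments form a mismatch. Summing over $u'$ and $v$ gives $AX=XB$, where $A$ and $B$ are the adjacency matrices of $G$ and $H$.

Consider sets $J\subseteq V(G)$ and $J'\subseteq V(H)$ together with a coloring of $J\sqcup J'$. A live view \emph{supports} them if $X_{uv}>0$ implies that either $u\notin J$ and $v\notin J'$, or $u\in J$ and $v\in J'$ have the same color. Each color then occurs equally often on the two sides. To \emph{refine} means to run color refinement on $G[J]\sqcup H[J']$ until it stabilizes.

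\begin{claim}[\cite{Tin86,RSU94}]\label{clm:refine}
A view that supports a coloring also supports its refinement.
\end{claim}

\begin{proof}
Restrict $A$, $B$, and $X$ to $J$ and $J'$; the relation $AX=XB$ persists. Let $a_u$ and $b_v$ count the neighbors of $u$ and $v$ that have some fixed color. Then $Xb=a$ and $X^{\top}a=b$, so $\sum_{u,v}X_{uv}(a_u-b_v)^2=0$. Thus the view supports each round of refinement.
\end{proof}

\subsection{Positions and plays}

A \emph{position} is a pair $(J,J')$ with a stable coloring in which each color occurs equally often on the two sides. Its \emph{flipped graphs} are obtained by complementing the edges between two color classes, or within one class, whenever more than half of those pairs are edges. The same choices are made on both sides. In a flipped graph, each node is adjacent to at most half of any class, and nodes in singleton classes are isolated. The components of the flipped graphs are called \emph{sections}.

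A position is \emph{connected} if $J$ is a single section and $|J|\ge2$. Its \emph{width} is then the smallest size of a color class in $J$, which is at least $2$. Its \emph{pivot} is the least node of $J$ in a class of that size. There are three kinds of moves.
\begin{itemize}
\item \emph{Probe} (from a connected position): give a fresh color to the pivot and to some $v\in J'$ of the same color. Refine.
\item \emph{Trim} (when $J$ has several sections): restrict each side to its section with more than $|J|/2$ nodes. Refine.
\item \emph{Jump} (when $J$ has several sections): choose $u\in J$ and $v\in J'$ of the same color whose sections have at most $|J|/2$ nodes. Restrict to those sections, give $u$ and $v$ a fresh color, and refine.
\end{itemize}
A move is legal if it can be carried out and produces a position. A \emph{play} is a sequence of legal moves that starts from the refined trivial coloring of $V(G)\sqcup V(H)$. Plays depend only on $G$ and $H$. The pivots in a play are distinct, so it visits at most $n$ connected positions. It also has at most $n$ trims and at most $\log n$ jumps.

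\begin{claim}\label{clm:width}
The widths $w_1,w_2,\ldots$ of the connected positions in any play satisfy $\sum_j\log w_j=O(n)$.
\end{claim}

\begin{proof}
Fix $w\ge2$. We show that at most $4n/w+1$ connected positions have width at least $w$. The claim follows by summing over $w=2,4,8,\ldots$ up to $n$.

At such a position let $c$ be the number of colors, and put $\Psi=c-4|J|/w\in[-4n/w,0]$. It suffices to show that $\Psi$ increases by at least $1$ from one such position to the next. Let $Z$ be the set of nodes of $G$ discarded in between. At most $|Z|/w$ classes disappear, so $\Psi$ increases by at least $3|Z|/w$. We may therefore assume that $|Z|<w/3$. Then no class disappears, and we are done if some class splits.

In the remaining case, the later classes are exactly the sets $Y\smallsetminus Z$ for the earlier classes $Y$. The earlier pivot received its own color, so it lies in $Z$. When a node is discarded, it lies outside the retained section, so its adjacency to a retained node depends only on the color of the latter. Hence, in the earlier flipped graph, each node of $Z$ is adjacent to all or none of $Y\smallsetminus Z$. Since $|Y\smallsetminus Z|>|Y|/2$, it is adjacent to none. This disconnects the nonempty set $Z$ from the rest, contradicting that the earlier position is connected.
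\end{proof}

Fix a seed $r$. The \emph{cost} of a connected position with pivot $u$ is the least length at which the strings $r_u(v)$ have distinct prefixes, where $v$ ranges over the nodes of $J'$ that have the color of $u$. The cost of a play is the sum of the costs of its connected positions.

\begin{claim}\label{clm:seed}
There are a constant $C$ and a list of $n^2+1$ seeds such that, for every pair $(G,H)$, some listed seed gives all plays cost at most $Cn$.
\end{claim}

\begin{proof}
Fix $(G,H)$. Generate a play at random by choosing probes uniformly, the trim with probability $1/2$, and each jump with probability $1/(2n^2)$. By Claim~\ref{clm:width}, each maximal play has probability at least $2^{-n}(2n^2)^{-\log n}\prod_jw_j^{-1}=2^{-O(n)}$. So there are $2^{O(n)}$ maximal plays.

Now fix a play and choose the seed uniformly. The costs $\ell_j$ of its connected positions are independent, because the pivots are distinct. A union bound over pairs of nodes gives $\Pr[\ell_j>2\log w_j+t]\le2^{-t}$ for $t\ge0$. Hence $\E[2^{(\ell_j-2\log w_j)/2}]\le2$, and
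\[
\Pr\Bigl[\sum_j\ell_j>2\sum_j\log w_j+t\Bigr]~\le~2^{n-t/2}.
\]
For a large enough $C$, a random seed therefore works for all plays with probability at least $1/2$. There are at most $2^{n^2}$ pairs $(G,H)$, so $n^2+1$ independent seeds serve all of them with positive probability.
\end{proof}

\subsection{Deriving the contradiction}

Use the listed seed that works for $(G,H)$. Call a position \emph{bad} if $G[J]$ and $H[J']$ are non-isomorphic as colored graphs, or equivalently, if the colored flipped graphs are non-isomorphic. By Claim~\ref{clm:refine}, the initial coloring is a position supported by the trivial view, and it is bad.

We show that from any bad position supported by the current view we can move to another one. A probe will extend the view by as many bits as the position costs, a jump by one pair, and a trim not at all. So the view stays within the permitted size, with one pair to spare. Since plays are finite, this is the desired contradiction. Note that a bad position has $|J|\ge2$.

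\emph{Connected positions.} Let $u$ be the pivot. Extend the empty string $\sigma_u$ to the length given by the cost, keeping the view live. Only one node $v$ of the right color is compatible with the new string, so now $X_{uv}=1$. By Claim~\ref{clm:refine}, the probe with this $v$ is legal and its result is supported. That result is still bad.

\emph{Other positions.} Suppose that $X_{uv}>0$ for some $u\in J$. Adding the pair $\pi(u)=v$ gives a live view. This view supports the coloring obtained by giving $u$ and $v$ a fresh color and refining. That coloring is also stable for the current flipped graphs, so it determines the distance in them from the fresh color. It follows that the sections of $u$ and $v$ have the same size, and that the extended view supports this pair of sections.

There must be $u\in J$ and $v\in J'$ with $X_{uv}>0$ whose sections are non-isomorphic as colored graphs. Otherwise, as $X$ is doubly stochastic, each isomorphism type of section would cover equally many nodes on the two sides, and the position would not be bad.

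If these two sections have at most $|J|/2$ nodes, add the pair $\pi(u)=v$ to the view and jump. If they are larger, each is the only section of its size on its side. Since $X$ matches only sections of equal size, the current view already supports them, and we trim. In both cases Claim~\ref{clm:refine} shows that the move is legal and that its result is supported, and the result is bad. This proves Theorem~\ref{thm:upper}.\qed

\begin{thebibliography}{99}\small
\bibitem{ADO21} A.~Atserias, A.~Dawar, and J.~Ochremiak. On the power of symmetric linear programs. \emph{J.~ACM}, 2021.
\bibitem{AM13} A.~Atserias and E.~Maneva. Sherali--Adams relaxations and indistinguishability in counting logics. \emph{SIAM J.~Comput.}, 2013.
\bibitem{AM14} P.~Aurora and S.~K.~Mehta. A geometric approach to graph isomorphism. \emph{ISAAC}, 2014.
\bibitem{Bab16} L.~Babai. Graph isomorphism in quasipolynomial time. \emph{STOC}, 2016.
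\bibitem{BP15} G.~Braun and S.~Pokutta. The matching polytope does not admit fully-polynomial size relaxation schemes. \emph{SODA}, 2015.
\bibitem{CFI92} J.-Y.~Cai, M.~F\"urer, and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 1992.
\bibitem{CLRS16} S.~O.~Chan, J.~R.~Lee, P.~Raghavendra, and D.~Steurer. Approximate constraint satisfaction requires large LP relaxations. \emph{J.~ACM}, 2016.
\bibitem{CG84} D.~Corneil and M.~Goldberg. A non-factorial algorithm for canonical numbering of a graph. \emph{J.~Algorithms}, 1984.
\bibitem{LS26} Exponential lower bounds for DAG-like Lov\'asz--Schrijver proofs with squares. Preprint, 2026.
\bibitem{BI26} Exponential lower bounds for linear and semidefinite formulations and their approximations via bounded independence. arXiv:2612.35578, 2026.
\bibitem{FMPTW15} S.~Fiorini, S.~Massar, S.~Pokutta, H.~R.~Tiwary, and R.~de~Wolf. Exponential lower bounds for polytopes in combinatorial optimization. \emph{J.~ACM}, 2015.
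\bibitem{Gol83} M.~Goldberg. A nonfactorial algorithm for testing isomorphism of two graphs. \emph{Discrete Appl.\ Math.}, 1983.
\bibitem{GJW18} M.~G\"o\"os, R.~Jain, and T.~Watson. Extension complexity of independent set polytopes. \emph{SIAM J.~Comput.}, 2018.
\bibitem{GLMWZ16} M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman. Rectangles are nonnegative juntas. \emph{SIAM J.~Comput.}, 2016.
\bibitem{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoret.\ Comput.\ Sci.}, 2001.
\bibitem{Hru12} P.~Hrube\v{s}. On the nonnegative rank of distance matrices. \emph{Inform.\ Process.\ Lett.}, 2012.
\bibitem{Hru20} P.~Hrube\v{s}. On $\epsilon$-sensitive monotone computations. \emph{Comput.\ Complexity}, 2020.
\bibitem{KPT12} V.~Kaibel, K.~Pashkovich, and D.~O.~Theis. Symmetry matters for sizes of extended formulations. \emph{SIAM J.~Discrete Math.}, 2012.
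\bibitem{KMR17} P.~Kothari, R.~Meka, and P.~Raghavendra. Approximating rectangles by juntas and weakly-exponential lower bounds for LP relaxations of CSPs. \emph{STOC}, 2017.
\bibitem{Mal14} P.~Malkin. Sherali--Adams relaxations of graph isomorphism polytopes. \emph{Discrete Optim.}, 2014.
\bibitem{ODo14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.
\bibitem{OWWZ14} R.~O'Donnell, J.~Wright, C.~Wu, and Y.~Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. \emph{SODA}, 2014.
\bibitem{OP17} M.~de~Oliveira~Oliveira and P.~Pudl\'ak. Representations of monotone Boolean functions by linear programs. \emph{CCC}, 2017.
\bibitem{Onn09} S.~Onn. Two graph isomorphism polytopes. \emph{Discrete Math.}, 2009.
\bibitem{Par26} F.~Part. Nonnegative rank bounds for the algebraic monotone calculus. arXiv:2611.01055, 2026.
\bibitem{PR18} T.~Pitassi and R.~Robere. Lifting Nullstellensatz to monotone span programs over any field. \emph{STOC}, 2018.
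\bibitem{RSU94} M.~Ramana, E.~Scheinerman, and D.~Ullman. Fractional isomorphism of graphs. \emph{Discrete Math.}, 1994.
\bibitem{Raz90} A.~Razborov. Applications of matrix methods to the theory of lower bounds in computational complexity. \emph{Combinatorica}, 1990.
\bibitem{Rot17} T.~Rothvo\ss. The matching polytope has exponential extension complexity. \emph{J.~ACM}, 2017.
\bibitem{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. \emph{FOCS}, 2008.
\bibitem{SSC14} A.~Snook, G.~Schoenebeck, and P.~Codenotti. Graph isomorphism and the Lasserre hierarchy. arXiv:1401.0758, 2014.
\bibitem{Tin86} G.~Tinhofer. Graph isomorphism and theorems of Birkhoff type. \emph{Computing}, 1986.
\bibitem{Yan91} M.~Yannakakis. Expressing combinatorial optimization problems by linear programs. \emph{J.~Comput.\ System Sci.}, 1991.
\end{thebibliography}

\end{document}
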